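\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\im}{Im}

\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\p{\mathfrak p}
\def\F{\mathcal F}
\def\E{\mathcal E}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cV{\mathcal V}
\def\bG{\mathbf G}

\begin{document}

\title[Classification of foliations with vanishing Chern classes]{Classification of foliations with vanishing Chern classes}
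\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to finite \'etale coverings, the smooth foliations $\F$ with $c_1(T\F)=c_2(T\F)=0$ on arbitrary compact K\"ahler manifolds. They are exactly the twists, by commuting vector fields, of flat linear foliations on smooth families of complex tori. On non-uniruled manifolds the twist is trivial. We deduce the optimal bound, in terms of the codimension, for the number of moduli of the tori. In the projective case we determine, for almost all primes, which Frobenius pull-backs of $T\F$ are semi-stable.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

By the theorems of Yau and Bieberbach, the compact K\"ahler manifolds with $c_1=c_2=0$ are the finite \'etale quotients of complex tori. Pereira and Touzet \cite{PT} studied the same condition on the tangent sheaf of a foliation. On non-uniruled projective manifolds they described such foliations over a Zariski open set. Here we describe smooth foliations of this kind at every point, on any compact K\"ahler manifold, and we prove that the description has a converse.

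A distribution on $X$ is given by a saturated subsheaf of $TX$. It is a foliation if this subsheaf is involutive, and it is smooth if this subsheaf is a subbundle. Manifolds are connected, Chern classes are taken in real cohomology, and the Zariski topology is the analytic one. A very general point is a point outside a countable union of proper analytic subsets.

\subsection{Previous results}

\subsubsection{Trivial tangent bundle}
When $T\F$ is trivial, the foliation comes from a subgroup of $\Aut^0(X)$, whose structure was determined by Fujiki \cite{Fu1} and Lieberman \cite{Li}. Amor\'os, Manjar\'in and Nicolau \cite{AMN} proved that a finite \'etale covering of $X$ then deforms to a suspension over a torus, and even to a product with a torus.

\subsubsection{Non-uniruled projective manifolds}
Suppose that $X$ is projective and non-uniruled, and that $c_1(T\F)=c_2(T\F)=0$. It is shown in \cite{PT} that $T\F$ is defined by a unitary representation $\rho$ of $\pi_1(X)$. The structure theorem \cite[Theorem 3]{PT} states that, on a finite \'etale covering, $\F$ is tangent to a \emph{meromorphic} fibration whose \emph{general} fiber is an Abelian variety. The same paper shows that $\rho$ has finite image in codimension two, and uses a family of Faltings \cite{Fa} to obtain infinite image in codimension three.

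\subsubsection{Numerically flat foliations}
Druel, Pereira, Pym and Touzet \cite{DPPT} treated smooth foliations with numerically flat tangent bundle on compact K\"ahler manifolds. They proved that $T\F$ is hermitian flat and that the universal covering splits. They also described the closure of each individual leaf. Their theorem, recalled in \S\ref{S:flatness}, is our starting point. It leaves open how the closures of the leaves fit together.

\subsection{Twisted linear foliations}\label{S:data}
In this paper a \emph{variation} $H$ on a complex manifold $B$ is a local system of lattices $H_\Z$, together with complex structures $J$ on the fibers of $H_\R$, subject to two conditions. Write $H_\C=H^+\oplus H^-$ for the decomposition into eigenbundles of $J$ with eigenvalues $i$ and $-i$. We require $H^-$ to be a holomorphic subbundle of the flat bundle $H_\C$. We also require a flat real alternating form $Q$ such that $Q(\cdot,J\cdot)$ is symmetric and positive definite. Thus $H$ is a variation of Hodge structures with $H^{-1,0}=H^+$ and $H^{0,-1}=H^-$, polarized over $\R$. Locally, $J$ is a holomorphic map to a Siegel space, the period map.

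Our models depend on the following data.
\begin{enumerate}
\item A compact K\"ahler manifold $B$ and a variation $H$ on $B$.
\item A flat torsor $p:M\to B$ under $H_\R/H_\Z$. That is, $M$ is glued from local copies of the bundle of real tori $H_\R/H_\Z$ by flat translations. Its real tangent bundle is the sum of a horizontal part $T_\R B$ and a vertical part $H_\R$; we omit $p^*$.
\item A local subsystem $U\subset H_\R$, stable under $J$, on which $J$ is flat. We write $U_\C=U^+\oplus U^-$ and $P=H^-\oplus U^+$. A local section of the holomorphic bundle $P$ is \emph{adapted} if its coordinates in a flat frame are holomorphic functions of the period map.
\item A holomorphic bundle map $\theta:P\to TB$ such that
\begin{enumerate}
\item the differential of the period map vanishes on the image of $\theta$;
\item $[\theta h,\theta h']=0$ for adapted sections $h,h'$;
\item $\theta$ vanishes at some point of $B$.
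\end{enumerate}
\end{enumerate}
Define an almost complex manifold $M_\theta$, with underlying manifold $M$, by
\[
T^{0,1}M_\theta=T^{0,1}B\oplus\{h+\theta h \mid h\in H^-\}.
\]
Let $T\F_\theta$ be the image of $\{u+\theta u\mid u\in U^+\}$ in $TM_\theta=T_\C M/T^{0,1}M_\theta$. We call $(M_\theta,\F_\theta)$ a \emph{twisted linear foliation}.

When $\theta=0$, the map $p$ is a smooth holomorphic fibration by complex tori, and $\F_0$ is linear on each fiber. We say that $U$ is \emph{dense} in $H$ if, at every point, no proper rational Hodge substructure of $H$ contains $U$ in its real span. This means that every leaf of $\F_0$ is Zariski dense in a fiber of $p$.

\subsection{Structure theorem}
The following classification is our main result.

\begin{THM}\label{TI:A}
For every choice of data as above, $M_\theta$ is a compact K\"ahler manifold and $\F_\theta$ is a smooth foliation with $c_1(T\F_\theta)=c_2(T\F_\theta)=0$.

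Conversely, let $\F$ be a smooth foliation with $c_1(T\F)=c_2(T\F)=0$ on a compact K\"ahler manifold $X$. Then a finite \'etale covering of $(X,\F)$ is isomorphic to some $(M_\theta,\F_\theta)$ with $U$ dense in $H$. If $X$ is projective, one can also require that $p$ has a horizontal section.
\end{THM}

In particular, the fibration of \cite[Theorem 3]{PT} can be chosen without indeterminacy points and without singular or multiple fibers. On uniruled manifolds it exists after a deformation.

\begin{THM}\label{TI:B}
Let $\F$ be a smooth foliation with $c_1(T\F)=c_2(T\F)=0$ on a compact K\"ahler manifold $X$. After a finite \'etale covering, there is a holomorphic family $(X_t,\F_t)_{t\in\C}$ of smooth foliations with $c_1=c_2=0$ on compact K\"ahler manifolds with the following properties.
\begin{enumerate}
\item $(X_1,\F_1)=(X,\F)$.
\item There is a smooth morphism from $X_0$ onto a compact K\"ahler manifold whose fibers are complex tori and are exactly the Zariski closures of the leaves of $\F_0$.
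\item If $X$ is not uniruled, the family is constant. If $X$ is moreover projective, the morphism in (2) is an Abelian scheme.
\end{enumerate}
\end{THM}

If $X$ is not uniruled, then $KX$ is pseudo-effective \cite[Theorem 1.1]{Ou}, so every distribution with $c_1=0$ is a smooth foliation; see \cite[\S5]{LPT} and \cite[\S3]{DPPT}. In that case both theorems apply to arbitrary distributions. In general smoothness cannot be omitted, as a general vector field on $\PP^2$ shows.

The models are studied in Section \ref{S:models}, and the converse occupies Sections \ref{S:fibered}--\ref{S:structure}. The main difficulty is that, when $\rho$ has infinite image, the relevant automorphism groups live on the fibers of the Shafarevich map and could degenerate with them. We use Hodge theory to find inside these groups a compact torus whose action extends across all fibers. The manifold $B$ is its space of orbits.

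\subsection{Codimension and moduli}
Under the hypotheses of Theorem \ref{TI:B}, $T\F$ is defined by a unitary representation $\rho$. Let $v(\F)$ be the dimension of the Shafarevich variety of $\rho$. We will see that it is the generic rank of the period map of the family of tori in Theorem \ref{TI:B}. It vanishes exactly when $\rho$ has finite image.

\begin{THM}\label{TI:C}
Let $\F$ be a smooth foliation of codimension $q$ with $c_1(T\F)=c_2(T\F)=0$ on a compact K\"ahler manifold, and let $v=v(\F)$. Then
\[
q\ge v+2\sqrt v .
\]
Every pair of non-negative integers $(q,v)$ satisfying this inequality occurs on a non-uniruled projective manifold.
\end{THM}

For $q\le2$ this gives $v=0$, which is the finiteness statement behind \cite[Theorem 4]{PT}.

\subsection{Arithmetic}
Suppose now that $X$ is projective and polarized. For foliations which are maximal among those with vanishing Chern classes, \cite[Theorem 5]{PT} shows that infinite monodromy forces Frobenius instability of $T\F$ at a dense set of primes. We remove the maximality hypothesis and identify the primes.

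The characters of the irreducible summands of $\rho$ take values in a Galois number field $E\subset\C$; see Section \ref{S:arith}. For $\tau\in\Gal(E/\Q)$, let $\rho^\tau$ be the conjugate representation. We call it unitary if it preserves a positive definite hermitian form. Let $R\subset\C$ be a finitely generated $\Z$-algebra containing $\mathcal O_E$ over which $X$, $\F$ and the polarization are defined. If $\p\subset R$ is a maximal ideal whose residue characteristic is unramified in $E$, let $\phi_\p\in\Gal(E/\Q)$ be the arithmetic Frobenius element of $\p\cap\mathcal O_E$. We denote by $\Frob$ the absolute Frobenius morphism of the reduction $X_\p$.

\begin{THM}\label{TI:D}
Let $\F$ be a smooth foliation with $c_1(T\F)=c_2(T\F)=0$ on a polarized projective manifold. There is a non-empty open subset of $\Spec R$ such that, for every maximal ideal $\p$ in it and every $k\ge1$,
\[
(\Frob^k)^*T\F_\p \text{ is semi-stable}\iff \rho^{\phi_\p^j}\text{ is unitary for } 1\le j\le k.
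\]
In particular, $T\F_\p$ is strongly semi-stable for a dense set of maximal ideals. Moreover, $\rho$ has infinite image if and only if $\Frob^*T\F_\p$ is not semi-stable for a dense set of maximal ideals.
\end{THM}

For the unitary summands of the Hodge bundle on quaternionic Shimura curves, this behavior was found by Sheng, Zhang and Zuo \cite{SZZ}.

\section{Twisted linear foliations}\label{S:models}

\subsection{Hodge theory}
We will use three standard facts about a variation $H$.

\medskip\noindent\textbf{(H1)} The Hodge metric on $H_\C/H^-\simeq(H^-)^*$ is semi-negatively curved, and its curvature is given by the differential of the period map \cite[\S7]{Sc}. Hence the squared norm of a holomorphic section of this bundle, or of one of its exterior powers, is plurisubharmonic. If a holomorphic section of $H_\C/H^-$ has constant norm, then its lift to $H^+$ is flat. The same holds after tensoring with a unitary local system.

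\medskip\noindent\textbf{(H2)} On a compact K\"ahler manifold, forms with values in a polarized variation of Hodge structures are bigraded by total type, and the K\"ahler identities hold \cite[\S2]{Zu}. The cohomology groups carry functorial Hodge structures. These are polarizable over $\Q$ if the manifold is projective and the coefficients are polarized over $\Q$. By the K\"ahler identities, a $1$-form is harmonic if and only if its components of pure total type are closed. In particular, harmonic $1$-forms pull back to harmonic $1$-forms.

\medskip\noindent\textbf{(H3)} Suppose the base is Zariski open in a compact K\"ahler manifold. Then $H_\Q$ is semi-simple, and
\[
H_\C=\bigoplus_iV_i\otimes W_i,
\]
where the $V_i$ are polarized complex variations on pairwise non-isomorphic irreducible local systems, and the $W_i$ are constant complex Hodge structures \cite[1.11--1.13]{De}. The local system $V_i$ is unitary exactly when it has a single Hodge type. Since $H$ has only two Hodge types, one of $V_i$, $W_i$ has a single type.

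\medskip
In the setting of (H3), the algebra $\E=\End(H_\Q)$ of flat endomorphisms is semi-simple and carries a Hodge structure of weight zero. Each of its one-sided ideals is generated by an idempotent.

\subsection{Integrability and K\"ahler metrics}
The next proposition is the first half of Theorem \ref{TI:A}.

\begin{prop}\label{P:model}
For any data as in \S\ref{S:data}, $M_\theta$ is a compact K\"ahler manifold and $\F_\theta$ is a smooth foliation with $T\F_\theta\simeq p^{-1}U^+\otimes\mathcal O_{M_\theta}$. The pairs $(M_{t\theta},\F_{t\theta})$, $t\in\C$, form a holomorphic family.
\end{prop}

\begin{proof}
The bundle $H^-$ has local adapted frames, and flat sections of $U^+$ are adapted. For $h$ adapted put $e_h=h+\theta h$, and let $z_j$ be local coordinates on $B$. By (a), (b) and the holomorphy of $h$ and $\theta$, the complex vector fields $e_h$ and $\partial/\partial\bar z_j$ all commute. Hence $M_\theta$ is a complex manifold, by the Newlander--Nirenberg theorem. For the same reason, as $u$ runs through a flat frame of $U^+$, the $(1,0)$-parts of the $e_u$ are holomorphic and commute. They are pointwise independent, which proves the assertion on $\F_\theta$. The same argument for $t\theta$ over $B\times\C$ gives the family.

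It remains to construct a K\"ahler form. Let $\omega$ be a K\"ahler form on $B$. Then $h\mapsto\iota_{\theta h}\omega$ is a $\bar\partial$-closed $(0,1)$-form with values in $(H^-)^*\simeq H_\C/H^-$. By (H2), the $\bar\partial$-harmonic forms of this kind are the $\bar\sigma$, where $\sigma$ is a closed holomorphic $1$-form with values in $H^-$. The pointwise inner product of $\iota_\theta\omega$ with $\bar\sigma$ is a constant multiple of the trace of $\theta\circ\sigma:TB\to TB$. This trace is a holomorphic function, so it is zero by (c). Therefore there is a smooth section $\mu$ of $(H^-)^*$ with
\[
\bar\partial(\mu(h))=\iota_{\theta h}\omega
\]
for every holomorphic section $h$ of $H^-$.

Let $\beta:T_\R M\to H_\R$ be the vertical projection. It is a closed $1$-form, and it is complex linear for the complex structure of $M_\theta$. Let $\beta^-$ be its component in $H^-$. Then $\eta=\mu(\beta^-)$ is a $(0,1)$-form on $M_\theta$. We claim that
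\[
\Omega=p^*\omega+d(\eta+\bar\eta)
\]
has type $(1,1)$. Let $h,h'$ be adapted sections of $H^-$, and let $\bar w,\bar w'$ be among the $\partial/\partial\bar z_j$. Then $\Omega(\bar w,\bar w')=0$ and
\[
\Omega(\bar w,e_h)=-\omega(\theta h,\bar w)+\bar w(\mu(h))=0 .
\]
The remaining component
\[
\kappa(h,h')=\Omega(e_h,e_{h'})=(\theta h)(\mu(h'))-(\theta h')(\mu(h))
\]
is a section of $\bigwedge^2(H^-)^*$ on $B$. It is holomorphic, because $\bar w(\kappa(h,h'))=d\omega(\theta h,\theta h',\bar w)=0$. By (H1) its norm is constant, and by (c) it vanishes somewhere. Thus $\kappa=0$, and the claim follows.

The form $\eta$ vanishes on the horizontal leaves, so $\Omega$ restricts to $\omega$ on them. The form $Q(\beta\,\cdot,\beta\,\cdot)$ is closed, of type $(1,1)$ and semi-positive, and its kernel is the horizontal distribution. Adding a large multiple of it to $\Omega$ gives a K\"ahler form.
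\end{proof}

\subsection{Example}
The twist cannot be avoided, even when $U$ has no summand with finite monodromy. Start with data (1)--(3) over a manifold $B_0$, with $U\neq0$. Let $B\to B_0$ be the fiberwise projective completion of the total space of $P$, and pull the data back to $B$. Let $\theta$ be the infinitesimal action of $P$ by translations. It vanishes along the divisor at infinity, and (a) and (b) are clear.

The leaves of $\F_\theta$ project to the orbits of the translations by $U\subset P$. Hence a leaf over the finite part of $B$ accumulates on the invariant divisor at infinity. Its Zariski closure contains a smaller invariant subvariety, so it is not an \'etale quotient of a torus with a linear foliation.

\section{Flatness and the Shafarevich map}\label{S:fibered}

From now on $\F$ is a smooth foliation with $c_1(T\F)=c_2(T\F)=0$ on a compact K\"ahler manifold $X$.

\subsection{Flatness of the tangent bundle}\label{S:flatness}
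We need the following part of \cite[Theorem 1.1]{DPPT}.

\begin{thm}\label{T:DPPT}
Suppose that $T\F$ is numerically flat. Then $T\F$ is hermitian flat and is a direct summand of $TX$. The Zariski closure of any leaf is a finite \'etale quotient of an equivariant compactification of an abelian Lie group, on which $\F$ is induced by a subgroup.
\end{thm}

The hypothesis always holds in our situation. The argument with rational curves below is a familiar one; compare \cite{Dr,LPT}.

\begin{lemma}
The bundle $T\F$ is numerically flat.
\end{lemma}

\begin{proof}
A semi-stable bundle with $c_1=c_2=0$ on a compact K\"ahler manifold is numerically flat; see \cite{Si} for the projective case and \cite{LNZ} in general. Suppose that $T\F$ is not semi-stable with respect to some K\"ahler class, and let $\mathcal A$ be its maximal destabilizing subsheaf. Comparing slopes, the bracket $\bigwedge^2\mathcal A\to T\F/\mathcal A$ vanishes. So $\mathcal A$ is a foliation of positive minimal slope. Such a foliation is induced by a meromorphic fibration with rationally connected general fibers \cite[Corollary 1.5]{CaoP}; this extends \cite{CP} and builds on \cite{Ou}.

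Hence there is a non-constant free rational curve $\nu:\PP^1\to X$ tangent to $\F$. Bott's connection makes $\nu^*(TX/T\F)$ flat, so $\deg\nu^*TX=0$. But freeness gives $\deg\nu^*TX\ge2$.
\end{proof}

Let $\rho$ be the unitary monodromy representation of $T\F$. Let $U$ be the local system of flat sections, viewed as a real local system with a flat complex structure. We identify holomorphic vector fields with real vector fields whose flows are holomorphic, and write $\xi(u)$ for the vector field given by a local section $u$ of $U$. A holomorphic projection $TX\to T\F$ is a holomorphic $1$-form with unitary flat coefficients, so it is closed. It follows that the fields $\xi(u)$ commute.

After a finite \'etale covering we may assume, and will assume until the end of Section \ref{S:structure}, that \emph{$\im\rho$ is torsion free and has connected Zariski closure}. A subgroup of finite index then has the same two properties and the same invariant vectors.

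\subsection{Fibered foliations}\label{S:resolution}
Let $W$ be an irreducible invariant subvariety of a compact K\"ahler manifold with a smooth foliation. Locally, $W$ is the product of a plaque and an analytic set. Hence the foliation lifts to the functorial resolution \cite{Wl} of $W$, which is a compact K\"ahler manifold. The lift is smooth, and its tangent bundle is the pull-back of the original one. We call this an \emph{equivariant resolution}.

We say that $\F$ is \emph{fibered} by $f:X\to S$ if $f$ is a surjective morphism with connected fibers onto a compact K\"ahler manifold, $\F$ is tangent to the fibers, and $U$ is pulled back from $S$.

Recall the Shafarevich map of $\rho$ \cite{Ca,Ko}. It is an almost holomorphic fibration $X\dashrightarrow S$ such that $\rho$ has finite image on the general fiber. It contracts every irreducible subvariety through a very general point on whose normalization $\rho$ has finite image. We may take $S$ smooth and K\"ahler.

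\begin{lemma}\label{L:fibered}
The graph of the Shafarevich map has an equivariant resolution $X'$, and the lift of $\F$ to $X'$ is fibered by $X'\to S$.
\end{lemma}

\begin{proof}
By Theorem \ref{T:DPPT}, on a finite covering of the closure of a leaf, $T\F$ is generically generated by global sections. Holomorphic sections of a unitary flat bundle on a compact variety are flat. Hence $\rho$ has finite image on this closure, and $\F$ is tangent to the fibers. The graph in $X\times S$ is therefore invariant.

Since $\im\rho$ is torsion free, $U$ is trivial on the general fiber and descends to a Zariski open subset of $S$. A power of a small loop around a boundary divisor lifts to a small loop around a divisor of $X'$. So the local monodromies have finite order and are trivial. Thus $U$ extends to $S$.
\end{proof}

When $\F$ is fibered, we use the same letter for a local system on $S$ and for its pull-back. We denote by $S^\circ$ a dense Zariski open set over which $f$ is smooth. Locally over $S$, the vector group $U$ acts on $X$ and preserves every fiber $X_s$.

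\subsection{Automorphism groups and cycles}\label{S:groups}
We recall the results of Fujiki \cite{Fu1} and Lieberman \cite{Li} in the form we need. For a compact K\"ahler manifold $Y$, the group $\Aut^0(Y)$ is Zariski open in a compact component of the Douady space of $Y\times Y$. Let $G$ be the Zariski closure in $\Aut^0(Y)$ of a connected commutative complex subgroup $G_1$.
\begin{itemize}
\item The group $G$ is connected and commutative. It preserves every compact analytic subset of $Y$, or of $TY$, which is preserved by $G_1$.
\item The image of $G$ in $\Alb(Y)$ is the smallest subtorus containing the image of $G_1$. The kernel has finitely many components. Its identity component $L$, the \emph{linear part} of $G$, is a linear algebraic group $(\C^*)^a\times\C^b$. It acts meromorphically, so the closures of its orbits are unirational.
\item Orbits and stabilizers are constructible, so an orbit of minimal dimension is compact. A compact orbit is a torus. It is fixed pointwise by $L$, and the Albanese map restricts to an isogeny from it onto a translate of the image of $G$.
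\end{itemize}
For a fibered foliation and $s\in S^\circ$, let $G_s$ be the Zariski closure of $\exp\xi(U_s)$ in $\Aut^0(X_s)$, and let $L_s$ be its linear part.

The Douady space and the cycle space of a compact space in Fujiki's class $\mathcal C$ have countably many irreducible components, each compact and in $\mathcal C$ \cite{Fu2}. We will use this as follows. Let $Z\to S$ be a morphism from a compact space in $\mathcal C$, on whose fibers $U$ acts holomorphically, locally over $S$. The pairs $(s,C)$, where $C$ is an invariant cycle in $Z_s$, form a closed analytic subset of the product of $S$ with the cycle space. Therefore:

\medskip\noindent\textbf{(C)} \emph{For very general $s$, every such pair $(s,C)$ belongs to a compact irreducible family of such pairs which dominates $S$.}

\medskip
The same is true if we require the cycles to meet a given compact analytic subset of $Z$.

\section{The variation attached to a foliation}\label{S:variation}

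In this section and the next one, $\F$ is fibered by $f:X\to S$.

\subsection{Construction}

\begin{lemma}\label{L:hull}
Let $H'$ be a variation on a Zariski open subset of a compact K\"ahler manifold, and let $U\subset H'_\R$ be a local subsystem. Then there is a subvariation $H\subset H'$ in which $U$ is dense. Every irreducible summand of $H_\C$ is conjugate under $\Aut(\C)$ to a summand of $U_\C$.
\end{lemma}

\begin{proof}
Use (H3) for $H'$. A local subsystem of $H'_\C$ has the form $N=\bigoplus V_i\otimes N_i$ with $N_i\subset W_i$. On $V_i\otimes W_i$, the operator $J$ acts either through $V_i$ alone or through a constant endomorphism of $W_i$. Hence $N+JN$ is again a local subsystem, with the same irreducible summands up to multiplicity.

Starting from $U_\C$, apply alternately $N\mapsto N+JN$ and $N\mapsto\sum_{\tau\in\Aut(\C)}\tau N$. The process stops at a local subsystem. At every point, its fiber is the smallest rational $J$-stable subspace containing $U_\C$.
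\end{proof}

The groups $H_1(X_s,\Z)/\text{torsion}$ form a variation $H'$ on $S^\circ$, polarized by a K\"ahler form $\omega$ of $X$. We identify $H'_{\R,s}$ with $\Lie\Alb(X_s)$.

\begin{prop}\label{P:H}
The maps $U_s\to\Lie G_s\to\Lie\Alb(X_s)$ embed $U$ as a local subsystem of $H'_\R$, compatibly with the complex structures. The subvariation $H$ given by Lemma \ref{L:hull} extends to a variation on $S$, in which $U$ is dense. The monodromy representation of $H$ has the same kernel as $\rho$.
\end{prop}

\begin{proof}
These maps form a holomorphic bundle map $j$ from $U\otimes_\C\mathcal O_{S^\circ}$ to $(f_*\Omega^1_{X/S})^*=H'_\C/H'^-$, given by contraction. It is injective, because a projection $TX\to T\F$ restricts to holomorphic $1$-forms on $X_s$.

The map $j$ is bounded. Indeed, let $\sigma\in H^0(X_s,\Omega^1)$ and let $u\in U_s$ be a unit vector. The function $\sigma(\xi(u))$ is constant, so
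\[
|\sigma(\xi(u))|^2\operatorname{vol}(X_s)\le \sup|\xi(u)|_\omega^2\int_{X_s}|\sigma|_\omega^2 .
\]
The volume is independent of $s$, the supremum is uniformly bounded, and the integral is a fixed multiple of the squared Hodge norm of $\sigma$. By (H1), $|j|^2$ is a bounded plurisubharmonic function on $S^\circ$. It is therefore constant, and $j$ is flat.

By Lemma \ref{L:hull} and semi-simplicity, $H$ and $U$ have monodromy representations with the same kernel. Thus $H_\Z$ extends to $S$. Siegel space is a bounded convex domain, so the period map extends by Riemann's theorem and the maximum principle. Density at the remaining points follows by applying Lemma \ref{L:hull} on $S$.
\end{proof}

Let $2g$ be the rank of $H$. For $s\in S^\circ$, the image of $G_s$ in $\Alb(X_s)$ has Lie algebra $H_{\R,s}$. Every compact orbit $O$ of $G_s$ has dimension $g$, and $H_1(O,\Q)=H_{\Q,s}$.

\subsection{A closed form}
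Restricting a class first to $X_s$ and then to $H_s\subset H_1(X_s)$ defines a morphism of Hodge structures
\[
\res:H^1(X,H_\Q)\longrightarrow\E=\End(H_\Q).
\]
A harmonic $1$-form $\gamma$ on $X$ with values in $H_\R$ restricts on $X_s$ to the pull-back of an invariant form on $\Alb(X_s)$. Hence, for $s\in S^\circ$,
\begin{equation}\label{E:res}
\gamma(w)=\res(\gamma)(h)\quad\text{if $w\in\Lie G_s$ has image $h\in H_{\R,s}$.}
\end{equation}
By continuity, $\gamma(\xi(u))=\res(\gamma)(u)$ at every point of $X$.

\begin{lemma}\label{L:beta}
There is a class $\beta_\Q\in H^1(X,H_\Q)$ with $\res(\beta_\Q)=1$.
\end{lemma}

\begin{proof}
The image of $\res$ is a left ideal of $\E$ and a Hodge substructure. Fix $s\in S^\circ$, and let $N\subset H_{\Q,s}$ be the common kernel of its elements. This is a Hodge substructure. Since the ideal is generated by an idempotent, it suffices to prove that $N=0$.

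Let $O$ be a compact orbit of $G_s$. A class $\sigma\in H^2(X,\C)$ restricts to an alternating form $\sigma_O$ on $H_1(O,\C)=H_{\C,s}$. If $\sigma$ has type $(a,b)$, its contraction with $T\F$ is a class in
\[
H^b(X,\Omega_X^{a-1}\otimes T\F^*)\subset H^1(X,(U^+)^*)\subset H^1(X,H_\C).
\]
Here we use $(U^+)^*\simeq U^-$, and the class is zero if $a=0$. As $\F$ is tangent to $O$, the restriction of this class to $O$ is the contraction of $\sigma_O$ with $U^+$. By the definition of $N$, we get $\sigma_O(U^+,N)=0$ for all $\sigma$. By conjugation, $\sigma_O(U,N)=0$.

Now $\{h\in H_{\Q,s}\mid\sigma_O(h,N)=0\text{ for all }\sigma\in H^2(X,\Q)\}$ is a Hodge substructure whose real span contains $U_s$. By density it is all of $H_{\Q,s}$. A K\"ahler class is non-degenerate on $O$, so $N=0$.
\end{proof}

Let $\beta$ be the harmonic representative of the $(0,0)$-component of $\beta_\Q$. It is a real closed $1$-form with values in $H_\R$, and $\res(\beta)=1$. Having total type $(0,0)$ means that
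\[
\beta:T_{\R}X\longrightarrow(H_\R,J)\quad\text{is complex linear.}
\]
If $X$ is projective, then $\res$ splits as a morphism of rational Hodge structures, by (H2). In that case we choose $\beta_\Q$ of type $(0,0)$, so that $[\beta]=\beta_\Q$.

For a smooth family of tori, the kernel of such a form is the flat structure known as the Betti foliation; see \cite{Cl} for the structure of smooth K\"ahler families of tori. The point here is that $\beta$ is also defined along the singular fibers of $f$.

\subsection{Two consequences of density}

\begin{lemma}\label{L:torus}
Let $s$ be any point of $S$, and let $O\subset X_s$ be an $\F$-invariant complex torus. Then the periods of $\beta$ on $O$ span $H_{\R,s}$ over $\R$.
\end{lemma}

\begin{proof}
The fields $\xi(u)$ restrict to invariant fields on $O$, so $U_s$ embeds in $H_1(O,\R)$. Let $N\subset H_1(O,\Q)$ be the Hodge substructure on which all classes in $\ker(\res)$ vanish. The harmonic representatives of these classes restrict to invariant forms on $O$, and they vanish on the fields $\xi(u)$. Hence $U_s\subset N_\R$.

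Since $[\beta]-\beta_\Q\in\ker(\res)_\R$, the classes $[\beta]$ and $\beta_\Q$ agree on $N$. So $\beta(N_\R)$ is both rational and $J$-stable. It contains $U_s$, and is therefore equal to $H_{\R,s}$.
\end{proof}

\begin{lemma}\label{L:vanishing}
Let $c\in H^1(X,H_\Q^*)$ be a class of type $(1,1)$ whose image in $H^1(X,U^*)$ is zero. Then $c=0$.
\end{lemma}

\begin{proof}
The set $I=\{e\in\E\mid e^*c=0\}$ is a right ideal and a Hodge substructure. The sum of the images of its elements is thus a Hodge substructure of $H_{\Q,s}$. The $Q$-orthogonal projection onto $U$ lies in $I_\R$, so by density this sum is everything. As $I$ is generated by an idempotent, $1\in I$.
\end{proof}

\section{The torus action}\label{S:action}

The aim of this section is the following statement.

\begin{prop}\label{P:action}
There is an $\R$-linear morphism of sheaves $\alpha:H_\R\to f_*TX$ with the following properties.
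\begin{enumerate}
\item For very general $s$, the field $\alpha(h)$ restricts on $X_s$ to an element of $\Lie G_s$ whose image in $\Lie\Alb(X_s)$ is $h$.
\item There is an integer $n\ge1$ such that $\exp\alpha(\lambda)$ is the identity for every local section $\lambda$ of $nH_\Z$.
\end{enumerate}
\end{prop}

By (1), \eqref{E:res} and continuity, the fields $\alpha(h)$ are tangent to all fibers of $f$, commute with each other and with the $\xi(u)$, and satisfy $\beta(\alpha(h))=h$.

\subsection{The family of groups}
Consider the relative Douady space of $X\times_SX$ over $S$. Let $D$ be a reduced irreducible component containing the graphs of all the automorphisms $\exp\xi(u)$ of all the fibers over $S^\circ$. Such a component exists because these graphs are parametrized by a connected manifold. It is compact and in $\mathcal C$. Locally over $S$, the group $U$ acts on $D$ through the second factor of $X\times_SX$. For $s\in S^\circ$, the closure $\overline{G_s}$ is an irreducible subvariety of $D_s$.

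The proof of the next lemma is the usual argument for Zariski closures of very general orbits; compare \cite{AC}.

\begin{lemma}\label{L:family}
There is a compact irreducible subvariety $\overline\bG\subset D$ whose very general fiber over $S$ is $\overline{G_s}$.
\end{lemma}

\begin{proof}
The identities of the $X_s$, $s\in S^\circ$, are dense in a compact subvariety $I\subset D$, a component of the relative Douady space of the diagonal. For $s\in S^\circ$, an invariant cycle of $D_s$ which meets $I$ contains $\overline{G_s}$.

By (C), for very general $s$ the cycle $\overline{G_s}$ belongs to a compact irreducible family of such cycles which dominates $S$. The general member of this family is reduced and irreducible. It follows that $\dim G_{s'}\le\dim G_s$ for all $s'\in S^\circ$. By symmetry, equality holds for very general $s'$. Over such a point, the reduced irreducible members of the family are dense and are all equal to $\overline{G_{s'}}$. Take for $\overline\bG$ the union of the members of the family.
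\end{proof}

We shrink $S^\circ$ so that $\overline\bG$ is flat over $S^\circ$, with reduced fibers.

\subsection{Extension across the singular fibers}

\begin{lemma}\label{L:extension}
Proposition \ref{P:action} holds if $L_s$ is unipotent for very general $s$.
\end{lemma}

\begin{proof}
Let $\Delta\to S$ be either the inclusion of a small ball in $S^\circ$, or a map from a disc sending $\Delta\setminus\{0\}$ into $S^\circ$. We trivialize $H$ over $\Delta$. We treat the two cases together, the case of a ball being settled first.

Let $Y\subset\Delta\times_SX$ and $\overline\bG_\Delta\subset\Delta\times_S\overline\bG$ be the reduced closures of the parts lying over $S^\circ$. Both are proper and flat over $\Delta$, and the fibers of $Y$ are connected. The space $\overline\bG_\Delta$ lies in the relative Douady space of $Y\times_\Delta Y$, since this is a closed condition. Let $\bG\subset\overline\bG_\Delta$ be the Zariski open subset of graphs of automorphisms of the possibly non-reduced fibers $Y_t$. By continuity, it contains the sections $\exp\xi(u)$.

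The space $\bG\times_\Delta\bG$ is flat over $\Delta$ and has reduced fibers over $S^\circ$. So it is reduced, and its fibers over any dense subset of $\Delta$ are dense in it. The fibers of $\bG$ are commutative groups over a dense subset: at very general points for a ball, and hence at all $t\ne0$ for a disc. It follows that $\bG$ is a commutative group over $\Delta$. Complex group spaces are smooth, so by flatness $\bG\to\Delta$ is a smooth family of commutative complex Lie groups.

The exponential map $\Lie(\bG/\Delta)\to\bG$ is a local biholomorphism. Its kernel $\Lambda$ is therefore \'etale over $\Delta$. Each element of $\Lambda_t$ extends to a local holomorphic section of $\Lambda$, and a section over a connected set which vanishes somewhere vanishes identically.

For $\lambda\in\Lambda_t$ and $y\in Y_t$, let $\pi(\lambda)\in H_\R$ be the integral of $\beta$ along the loop $[0,1]\ni a\mapsto\exp(a\lambda)y$. Since $\beta$ is closed, $\pi(\lambda)$ does not depend on $y$ and is constant along sections of $\Lambda$. We claim that
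\[
\pi:\Lambda_t\otimes\R\longrightarrow H_\R\quad\text{is bijective for every } t\in\Delta.
\]

\emph{Injectivity.} A finite $\Z$-independent subset of $\Lambda_t$ extends to sections which remain $\Z$-independent. It is thus enough to prove injectivity for a dense set of $t$. For a ball, take $t$ very general. Then $\Lambda_t=\pi_1(G_t)$ embeds in $H_\Z$, because $L_t$ is a vector group, and this embedding is $\pi$ by \eqref{E:res}. For a disc, take $t\ne0$.

\emph{Surjectivity.} The identity component $G$ of $\bG_t$ is Zariski open in a compact subvariety of the Douady space. The graph of its action on $Y_t$ is Zariski open in the corresponding compact universal family. Hence its orbits and stabilizers are constructible. An orbit $O$ of minimal dimension is compact, so it is a complex torus, and it is $\F$-invariant. The stabilizer has finitely many components, so $\Lambda_t=\pi_1(G)\to\pi_1(O)$ has finite cokernel. Lemma \ref{L:torus} now proves the claim.

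Composing $\pi^{-1}$ with $\Lambda_t\otimes\R\to\Lie\bG_t$, we attach to $h\in H_\R$ a section $\alpha(h)$ of $\Lie(\bG/\Delta)$. Locally it is a combination, with constant real coefficients, of holomorphic sections of $\Lambda$. So it is a holomorphic vector field on $Y$. The case of balls defines $\alpha$ over $S^\circ$, and (1) holds.

Consider a general point of a divisor contained in $X\setminus f^{-1}(S^\circ)$, and a small disc $\Delta\subset X$ transverse to the divisor at that point. Apply the above to $f:\Delta\to S$. The space $Y$ contains the graph of $\Delta\to X$, so $\alpha(h)|_{\Delta\setminus\{0\}}$ extends to a holomorphic section of $TX|_\Delta$. As this holds for all such discs, the negative Laurent coefficients of $\alpha(h)$ along the divisor vanish. By Hartogs' theorem, $\alpha$ extends over all of $S$.

Finally, choose $t$ very general in a ball and $n$ such that $nH_\Z\subset\pi(\Lambda_t)$. Then (2) holds near $t$, and hence everywhere by analytic continuation.
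\end{proof}

\subsection{Unipotency of the linear part}
The next argument is in the spirit of Manin's theorem of the kernel.

\begin{lemma}\label{L:unipotent}
If $\rho$ has no non-zero invariant vector, then $L_s$ is unipotent for very general $s$.
\end{lemma}

\begin{proof}
Let $\Pi\to X$ be the bundle of lines in $TX$, and let $\cL$ be its tautological line bundle. Locally over $S$, the action of $U$ lifts to $\Pi$ and to $\cL$. This defines a smooth foliation on $\Pi$, fibered over $S$, and a holomorphic partial connection on $\cL$ along it.

For $s\in S^\circ$ we have $\Alb(\Pi_s)=\Alb(X_s)$. By \S\ref{S:groups}, every invariant subvariety of $\Pi_s$ contains an invariant torus of dimension $g$. Hence an irreducible invariant subvariety of dimension $g$ is a torus without proper invariant subvarieties.

Let $s$ be very general, and suppose that $L_s$ contains an algebraic subgroup $\C^*$. Let $x\in X_s$ be a fixed point of $L_s$. By linearization, $\C^*$ acts non-trivially on $T_xX_s$. So there is an $L_s$-stable line $\ell\subset T_xX_s$ on which $\C^*$ acts non-trivially. The orbit $O=G_s\cdot\ell\subset\PP(TX_s)\subset\Pi_s$ is compact, of dimension $g$.

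\smallskip\emph{Step 1: an auxiliary foliation.}
By (C), $O$ lies in an irreducible subvariety of $\Pi$ which dominates $S$ and is swept out by invariant $g$-dimensional cycles contained in fibers. Take an equivariant resolution of this subvariety and apply Lemma \ref{L:fibered}. We obtain a compact K\"ahler manifold $W$, a map $W\to\Pi$, and a fibered foliation $\F'$ on $W$. We mark with a prime the objects attached to $\F'$.

The image of $\pi_1(W)$ has finite index in $\pi_1(S)$. So $U'$ has no non-zero invariant vector, and by Lemma \ref{L:hull} neither has its variation $H'$.

The general leaf closure of $\F'$ is a torus. Indeed, the locus where $W$ is not isomorphic to its image is invariant, so a general member of our family of tori does not meet it. Since tori contain no rational curves, the linear parts of the groups $G'_{s'}$ are trivial for general $s'$. Lemma \ref{L:extension} thus gives a morphism $\alpha'$, and we replace $H'_\Z$ by $nH'_\Z$. Since $\Lie G'_{s'}\to H'_{\R,s'}$ is an isomorphism of complex vector spaces, $\alpha'$ is complex linear at every point of $W$ and restricts to $\xi'$ on $U'$.

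\smallskip\emph{Step 2: $\cL$ is flat along the orbits.}
Locally over the base of $W$, the compact torus $H'_\R/H'_\Z$ acts on $W$ by biholomorphisms. Averaging over it is a globally defined operator on forms, which is a retraction of complexes onto the invariant forms. The inclusion of the invariant forms is a quasi-isomorphism over small open subsets of the base, and hence globally by Mayer--Vietoris. So averaging preserves cohomology classes. By the $\partial\bar\partial$-lemma, the pull-back of $\cL$ to $W$ has a hermitian metric whose Chern form $\Theta$ is invariant.

The $1$-form $c:h\mapsto\iota_{\alpha'(h)}\Theta$, with values in $H_\R'^*$, is closed and of total type $(1,1)$. It is therefore harmonic. Its class is rational. To see this, pull $\Theta$ back by the action map to the total space of the torus bundle $H'_\R/H'_\Z$ over $W$. The result is a sum of three closed forms, on which fiberwise multiplication by $2$ acts with eigenvalues $1,2,4$. Each of them thus has a rational class, and the middle one represents $[c]$ in the Leray decomposition.

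Along $\F'$, the Chern connection differs from the holomorphic partial connection by a smooth section $\varphi$ of $T\F'^*$. Up to a non-zero constant, $\bar\partial\varphi$ is the restriction of $c$ to $U'^+$. This restriction is a closed $(0,1)$-form with unitary flat coefficients, so it is harmonic. Being $\bar\partial$-exact, it vanishes. This has two consequences. First, $\varphi$ is holomorphic, hence flat, hence zero. Second, $c$ vanishes on $U'$, so $c=0$ by Lemma \ref{L:vanishing}.

Thus the Chern connection is flat along the orbits, and its holonomy along the loop $a\mapsto\exp(a\alpha'(\lambda))w$ is locally constant in $w\in W$. This holonomy is a character of $H'_\Z$ which is invariant under monodromy. The group of coinvariants of $H'_\Z$ is finite, because $H'_\Q$ is semi-simple and has no invariants. So the character has finite order.

\smallskip\emph{Step 3: the contradiction.}
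Choose $w\in W$ above $\ell$, and let $A$ be the complex torus $H'_\R/H'_\Z$ at $w$. The orbit map of $w$ induces a holomorphic map $A\to\Pi$. Its image lies in $O$, by the density of $U'$. By Step 2, the pull-back of $\cL$ to $A$ has a finite flat multisection without zeros. This multisection is invariant under $U_s$, because $\varphi=0$.

Its image in $TX_s$ is a compact analytic set, disjoint from the zero section and invariant under $U_s$. It is therefore invariant under $G_s$. Its intersection with $\ell$ is a non-empty compact subset of $\ell\setminus\{0\}$ which is stable under $\C^*$. This is impossible.
\end{proof}

\subsection{Proof of Proposition \ref{P:action}}
Write $U=U_0\oplus U_1$, where $U_0$ is constant and $U_1$ has no invariant vectors. Both summands define foliations fibered by $f$, with variations $H_0$ and $H_1$. By Lemma \ref{L:hull}, $H_0$ is a constant local system and $H_1$ has no constant summand. Hence $H_\Q=H_{0,\Q}\oplus H_{1,\Q}$. The groups attached to the two foliations are subgroups of $G_s$, so we may define $\alpha$ on each summand separately. For $H_1$ this is done by Lemmas \ref{L:extension} and \ref{L:unipotent}.

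The fields $\xi(u)$, $u\in U_0$, are global. Let $G$ be the Zariski closure of their flows in $\Aut^0(X)$. It preserves every fiber of $f$. For $s\in S^\circ$, restriction to $X_s$ is a meromorphic homomorphism, so it maps $G$ onto the Zariski closure of $\exp\xi(U_0)$ in $\Aut^0(X_s)$. Thus $G$ maps onto the subtorus of $\Alb(X_s)$ defined by $H_0$, and the kernel has finitely many components. The induced map $\pi_1(G)\to H_{0,\Z}$ has finite cokernel and does not depend on $s$.

Choose a subgroup of $\pi_1(G)\subset\Lie G$ which maps isomorphically onto a sublattice of finite index. The $\R$-linear extension of the inverse map is the required $\alpha$ on $H_0$. \qed

\section{Structure theorem}\label{S:structure}

\subsection{Descent}\label{S:descent}
Apply Sections \ref{S:variation} and \ref{S:action} to the modification $X'\to X$ of Lemma \ref{L:fibered}, which we take projective if $X$ is. Replace $H_\Z$ by $nH_\Z$. Extend $\alpha$, $\xi$ and $\beta$ to the complexifications by $\C$-linearity, and define a holomorphic bundle map
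\begin{equation}\label{E:theta}
\theta:H^-\oplus U^+\to TX',\qquad \theta(h+u)=\xi(u)^{1,0}-\alpha(h+u)^{1,0}.
\end{equation}
Since $\beta$ is complex linear, $\beta(w^{1,0})$ is the component of $\beta(w)$ in $H^+$. Hence $\beta\circ\theta=0$.

Let $s$ be very general and let $O$ be a compact orbit of $G_s$. Along $O$, the image of $\theta$ is tangent to $O$. By \eqref{E:res}, $\beta$ is injective on the tangent spaces of $O$. Therefore
\begin{equation}\label{E:zero}
\theta\text{ vanishes along every compact orbit of $G_s$, for very general $s$.}
\end{equation}

All these objects descend to $X$. The local system $H_\Z$ descends because $\pi_1(X')=\pi_1(X)$. The period map descends because it is constant on the fibers of $X'\to X$. The vector fields descend by Hartogs' theorem. Finally, the harmonic representative of $[\beta]$ on $X$ pulls back to $\beta$, by (H2).

On $X$, the fields $\alpha(h)$ and $\xi(u)$ commute and annihilate the period map. The form $\beta$ is closed and complex linear, with $\beta(\alpha(h))=h$ and $\beta(\xi(u))=u$. The map $\theta$ defined on $X$ by \eqref{E:theta} vanishes at some point.

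\subsection{Making the action free}
Let $\tilde X$ be the universal covering and let $\hat X=\tilde X/\ker\rho$. The compact torus $K=H_\R/H_\Z$ acts on $\hat X$, and the action is locally free because $\beta\circ\alpha=1$. For $\lambda\in H_\Z$, the time one map of $\alpha(\lambda)$ on $\tilde X$ is a deck transformation $\gamma_\lambda\in\ker\rho$.

Represent $\beta_\Q$ by a cocycle $b:\pi_1(X)\to H_\Q$. Since $\res(\beta_\Q)=1$, we have $b(\gamma_\lambda)=\lambda$. As $\pi_1(X)$ is finitely generated, $b$ takes values in $\frac1NH_\Z$ for some $N$. It defines an affine action of $\pi_1(X)$ on the finite set $\frac1NH_\Z/H_\Z$. The stabilizer of $0$ has finite index and contains all the $\gamma_\lambda$. Passing to the corresponding covering, we may assume that $b$ takes values in $H_\Z$.

We claim that if $\gamma\in\pi_1(X)$, $h\in H_\R$ and $x\in\tilde X$ satisfy $\gamma x=\exp(\alpha(h))x$, then $h\in H_\Z$ and $\gamma=\gamma_h$. Indeed, the deck transformation $\rho(\gamma)$ of $\hat X$ preserves a compact orbit of $K$. So it has finite order and is trivial. Thus $\gamma$ commutes with the flows, and $h$ fixes a point of $\hat X$. By local freeness, $mh\in H_\Z$ for some $m\ge1$. Then $\gamma^m=\gamma_{mh}$, and applying $b$ gives $h=b(\gamma)\in H_\Z$. This proves the claim.

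It follows that $K$ acts freely on $\hat X$, and that $\im\rho$ acts freely and properly discontinuously on $\hat X/K$. The quotient $B$ is a compact differentiable manifold, and $p:X\to B$ is a bundle of real tori.

\subsection{Proof of Theorem \ref{TI:A}}
The first half of the theorem is Proposition \ref{P:model}. We now produce the data of \S\ref{S:data} from $(X,\F)$.

The closed form $\beta$ is a flat connection on the principal bundle $\hat X\to\hat X/K$, and it is equivariant under $\im\rho$. The local systems $H_\Z$ and $U$ descend to $B$, and $p$ becomes a flat torsor under $H_\R/H_\Z$. Its horizontal distribution is $\ker\beta$, and the vertical vector $h$ is $\alpha(h)$.

Since $\beta$ is complex linear, the horizontal leaves are complex submanifolds of $X$. They are permuted biholomorphically by $K$. So $B$ has a complex structure for which $p$ is a local biholomorphism on each horizontal leaf. Average a K\"ahler form of $X$ over $K$ and restrict it to the horizontal leaves. The result descends to a K\"ahler form on $B$.

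The period map and $\theta$ are $K$-invariant and holomorphic on $X$, and $\theta$ has horizontal image. Restricting them to the horizontal leaves, we see that $H$ is a variation on $B$, in which $U$ is dense, and that $\theta$ descends to a holomorphic map $P\to TB$. Conditions (a) and (c) were obtained in \S\ref{S:descent}. For an adapted section $h$, the field $\theta h$ is a linear combination of commuting holomorphic vector fields, with coefficients annihilated by all of them. This gives (b).

For $h\in H^-$ and $u\in U^+$, formula \eqref{E:theta} gives
\[
\alpha(h)+\theta h=\alpha(h)^{0,1},\qquad \alpha(u)+\theta u=\xi(u)^{1,0}+\alpha(u)^{0,1}.
\]
The first identity shows that $T^{0,1}M_\theta\subset T^{0,1}X$, and the two bundles have the same rank. So $X=M_\theta$. The second identity shows that $\F=\F_\theta$.

If $X$ is projective, then $[\beta]=\beta_\Q$. So $\beta$ has a primitive $\Phi:\tilde X\to H_\R$ with $\Phi(\gamma x)=\gamma\Phi(x)+b(\gamma)$. The set $\Phi^{-1}(H_\Z)$ is invariant under $\pi_1(X)$. Its image in $X$ is horizontal and meets each fiber of $p$ exactly once. \qed

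\subsection{Proof of Theorem \ref{TI:B}}
Take $(X_t,\F_t)=(M_{t\theta},\F_{t\theta})$. Assertions (1) and (2) follow from Proposition \ref{P:model} and the density of $U$.

If $X$ is not uniruled, then neither is the very general fiber of $X'\to S$. So $L_s$ is trivial and all orbits of $G_s$ are compact. By \eqref{E:zero}, $\theta=0$. If $X$ is also projective, then the horizontal section is holomorphic, $B$ is projective, and $p$ is an Abelian scheme. \qed

\section{Codimension and moduli}\label{S:codim}

In this section we prove Theorem \ref{TI:C}. The use of Galois conjugation follows \cite[\S5]{PT}.

\subsection{The inequality}
The numbers $q$ and $v$ do not change under finite \'etale coverings, so we keep the notation of Section \ref{S:structure}. The period map factors through the Shafarevich variety $S$. Conversely, the monodromy group of $H$ is discrete, so the period map induces a holomorphic map from $X$ to a quotient of Siegel space. On a component of a fiber of this map, the monodromy preserves a lattice and a positive definite form, and is finite. Hence $v$ is the generic rank of the period map. In particular $\dim B\ge v$.

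Let $r=\dim\F$. Since $q=\dim B+g-r$, it remains to prove that $g-r\ge2\sqrt v$.

Among the non-unitary local systems in (H3), choose representatives $V_1,\dots,V_k$ up to complex conjugation, and let $n_i$ be the rank of $V_i$. On the unitary isotypic components $J$ is flat. So the period map is determined by the Hodge filtrations of $V_1,\dots,V_k$. These are given by maps to Grassmannians of dimension at most $n_i^2/4$. Thus
\[
v\le\frac14\sum n_i^2\le\frac14\Big(\sum n_i\Big)^2 .
\]

We claim that $V_i\oplus\overline{V_i}$ embeds in $H_\C$. This is clear if $V_i\not\simeq\overline{V_i}$. Otherwise $V_i$ is self-dual, because it preserves a non-degenerate hermitian form. By Lemma \ref{L:hull}, it is Galois conjugate to an irreducible summand $V$ of $U^+$. Then $V$ is self-dual and unitary, so $V\simeq\overline V$. Hence $V$ occurs both in $U^+$ and in $U^-$. Since $H_\C$ is defined over $\Q$, the multiplicity of $V_i$ is also at least two. This proves the claim.

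The non-unitary components meet $U_\C$ trivially. Therefore $2(g-r)\ge2\sum n_i\ge4\sqrt v$.

\subsection{Examples}
Taking products with Abelian varieties foliated by points increases $q$ and preserves $v$. So it suffices to realize $q=v+m$, where $m=\lceil2\sqrt v\,\rceil$. For $v=0$, take an Abelian variety with $T\F=TX$. For $v\ge1$ we use a classical family of Abelian varieties over a unitary Shimura variety.

Put $a=\lfloor m/2\rfloor$ and $b=m-a$, so that $ab=\lfloor m^2/4\rfloor\ge v$. Let $F=\Q(\sqrt2,i)$, and consider on $H_\Z=\mathcal O_F^m$ the hermitian form
\[
|z_1|^2+\dots+|z_a|^2-\sqrt2\,\big(|z_{a+1}|^2+\dots+|z_m|^2\big).
\]
On $H_\R=\C^m\oplus\C^m$, it has signature $(a,b)$ on the first summand and is positive definite on the second. The integral points of its special unitary group contain a torsion free subgroup $\Gamma$ of finite index. This is a cocompact lattice of $SU(a,b)$.

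Let $\mathbb D$ be the bounded symmetric domain of negative $b$-planes in the first summand. At a point of $\mathbb D$, let $J$ be $-i$ on the corresponding plane and $i$ on its orthogonal complement in $H_\R$. This defines a variation on the $ab$-dimensional projective manifold $\Gamma\backslash\mathbb D$. Up to sign, it is polarized over $\Q$ by the trace of the imaginary part of the hermitian form. Let $U$ be the second summand.

Restrict the resulting Abelian scheme to a smooth complete intersection $B\subset\Gamma\backslash\mathbb D$ of dimension $v$, and take $\theta=0$. The total space is projective and contains no rational curve. The foliation has codimension $v+m$. Since $\Gamma$ acts faithfully on $U$, a subvariety with finite monodromy lies in a fiber over $B$. Hence $v(\F)=v$. \qed

\section{Arithmetic}\label{S:arith}

\subsection{Settling the notation}
Let $X$ be projective. The variation $H$ was constructed on a finite \'etale covering of $X$, and it is polarized over $\Q$. Its direct image is a variation on $X$ whose complexification contains $\rho$. By Lemma \ref{L:hull} and duality, there is therefore an Abelian scheme $\pi:A\to X$ such that the irreducible summands of $R^1\pi_*\C$ are exactly the Galois conjugates of those of $\rho$.

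Let $Z$ be the center of the algebra $\End(R^1\pi_*\Q)$. It is also the center of the semi-simple $\Q$-algebra spanned by the monodromy, and it is a product of number fields. The homomorphisms $\sigma:Z\to\C$ index the irreducible summands $V_\sigma$ of $R^1\pi_*\C$, and $\sigma(Z)$ is the field generated by the character of $V_\sigma$. This proves the existence of the field $E$. It also shows that $\sigma(Z)\subset E$, and that $V_{\tau\sigma}=V_\sigma^\tau$ for $\tau\in\Gal(E/\Q)$.

The elements of $Z$ act by scalars on the isotypic components. So they preserve the Hodge decomposition, and an order of $Z$ acts on $A$. The relative de Rham bundle $\cH=H^1_{dR}(A/X)$ decomposes into eigenbundles $\cH_\sigma$, compatibly with the Hodge filtration. Each $\cH_\sigma$ is a non-zero direct sum of copies of the degree zero bundle $\cV_\sigma=V_\sigma\otimes\mathcal O_X$. By (H1) and (H3) there are two cases.
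\begin{enumerate}
\item If $V_\sigma$ is not unitary, then the subbundle $F^1\cH_\sigma$ has positive degree.
\item If $V_\sigma$ is unitary, then $\cV_\sigma$ is semi-stable, and both $F^1\cH_\sigma$ and $\cH_\sigma/F^1\cH_\sigma$ are direct sums of copies of $\cV_\sigma$.
\end{enumerate}

\subsection{Proof of Theorem \ref{TI:D}}
We may enlarge $R$. Indeed, if $R\subset R'$ are finitely generated, the image of a non-empty open subset of $\Spec R'$ contains a non-empty open subset of $\Spec R$, and semi-stability is insensitive to field extensions.

We may thus assume that all the objects and isomorphisms above are defined over $R$, as is the decomposition of $T\F$ into bundles $\cV_\sigma$. We may also assume that the homomorphisms $\sigma$ remain distinct modulo every maximal ideal $\p$. By openness of semi-stability, we may assume that (1) and (2) hold modulo every $\p$.

Fix $\p$, with residue characteristic $p$, and write $\phi=\phi_\p$. We omit the index $\p$ on bundles. The conjugate filtration \cite[\S2.3]{Ka} gives an exact sequence
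\[
0\to\Frob^*(\cH/F^1\cH)\to\cH\to\Frob^*(F^1\cH)\to0,
\]
which is compatible with the endomorphisms of $A$. An endomorphism $z$ which acts on a bundle by $\sigma(z)$ acts on its Frobenius pull-back by $\sigma(z)^p=\phi\sigma(z)$. Hence we have exact sequences
\begin{equation}\label{E:conj}
0\to\Frob^*(\cH_\sigma/F^1\cH_\sigma)\to\cH_{\phi\sigma}\to\Frob^*(F^1\cH_\sigma)\to0 .
\end{equation}

If $V_\sigma$ is not unitary, then (1) shows that $(\Frob^k)^*\cV_\sigma$ is not semi-stable for any $k\ge0$. Suppose that $V_\sigma$ is unitary. An extension of two bundles of degree zero is semi-stable if and only if both are. So (2) and \eqref{E:conj} show that $(\Frob^{k+1})^*\cV_\sigma$ is semi-stable if and only if $(\Frob^k)^*\cV_{\phi\sigma}$ is. By induction on $k$, the bundle $(\Frob^k)^*\cV_\sigma$ is semi-stable if and only if $V_\sigma,V_{\phi\sigma},\dots,V_{\phi^k\sigma}$ are all unitary. Summing over the irreducible summands of $\rho$ gives the stated equivalence.

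By Chebotarev's theorem, every $\tau\in\Gal(E/\Q)$ is equal to $\phi_\p$ for a dense set of maximal ideals $\p$. Taking $\tau=1$ gives the assertion on strong semi-stability.

If $\rho$ has finite image, then every $\rho^\tau$ is unitary. Conversely, if every $\rho^\tau$ is unitary, then the monodromy of $R^1\pi_*\Z$ is bounded and preserves a lattice, so $\rho$ has finite image. Together with the equivalence for $k=1$, this proves the last assertion. \qed

\begin{thebibliography}{99}

\bibitem{AC} E. Amerik and F. Campana, \emph{Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial}, Pure Appl. Math. Q. 4 (2008).

\bibitem{AMN} J. Amor\'os, M. Manjar\'in and M. Nicolau, \emph{Deformations of K\"ahler manifolds with nonvanishing holomorphic vector fields}, J. Eur. Math. Soc. 14 (2012).

\bibitem{Ca} F. Campana, \emph{Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Soc. Math. France 122 (1994).

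\bibitem{CP} F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem{CaoP} J. Cao and M. P\u aun, \emph{Remarks on relative canonical bundles and algebraicity criteria for foliations in K\"ahler context}, arXiv:2502.02183.

\bibitem{Cl} B. Claudon, \emph{Smooth family of tori and linear K\"ahler groups}, Ann. Fac. Sci. Toulouse Math. 27 (2018).

\bibitem{De} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987.

\bibitem{Dr} S. Druel, \emph{Some remarks on regular foliations with numerically trivial canonical class}, \'Epijournal G\'eom. Alg\'ebrique 1 (2017).

\bibitem{DPPT} S. Druel, J. V. Pereira, B. Pym and F. Touzet, \emph{Numerically flat foliations and holomorphic Poisson geometry}, arXiv:2411.08806.

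\bibitem{Fa} G. Faltings, \emph{Arakelov's theorem for abelian varieties}, Invent. Math. 73 (1983).

\bibitem{Fu1} A. Fujiki, \emph{On automorphism groups of compact K\"ahler manifolds}, Invent. Math. 44 (1978).

\bibitem{Fu2} A. Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. RIMS 14 (1978); \emph{Countability of the Douady space of a complex space}, Japan. J. Math. 5 (1979); \emph{On the Douady space of a compact complex space in the category $\mathcal C$}, Nagoya Math. J. 85 (1982).

\bibitem{Ka} N. Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972).

\bibitem{Ko} J. Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993).

\bibitem{LNZ} C. Li, Y. Nie and X. Zhang, \emph{Numerically flat holomorphic bundles over non K\"ahler manifolds}, arXiv:1901.04680.

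\bibitem{Li} D. Lieberman, \emph{Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds}, Lecture Notes in Math. 670, Springer, 1978.

\bibitem{LPT} F. Loray, J. V. Pereira and F. Touzet, \emph{Singular foliations with trivial canonical class}, Invent. Math. 213 (2018).

\bibitem{Ou} W. Ou, \emph{A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.

\bibitem{PT} J. V. Pereira and F. Touzet, \emph{Foliations with vanishing Chern classes}, Bull. Braz. Math. Soc. 44 (2013). Theorem numbers refer to arXiv:1210.5916.

\bibitem{Sc} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem{SZZ} M. Sheng, J. Zhang and K. Zuo, \emph{Higgs bundles over the good reduction of a quaternionic Shimura curve}, arXiv:1002.3296.

\bibitem{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

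\bibitem{Wl} J. W\l odarczyk, \emph{Resolution of singularities of analytic spaces}, Proceedings of the G\"okova Geometry-Topology Conference 2008.

\bibitem{Zu} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).

\end{thebibliography}

\end{document}
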